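# Powers of the Gross–Schoen cycle and the conjectures of Faber and Pixton for curves with rational tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Faber's Gorenstein conjecture for $M_{g,n}^{rt}$ fails in every genus $g\ge4$ once $n\ge 3g-3$. We also show that Pixton's 3-spin relations are incomplete in the cohomology of $M_{g,n}^{rt}$ in every genus $g\ge6$ once $n\ge12g-12$. Both failures come from powers of the Gross–Schoen cycle. No computer calculation is used.

## 1. Introduction

We work over $\mathbb C$, with rational coefficients and $g\ge2$. Let $C_g^n$ be the $n$-th fibre power of the universal curve $\pi:C_g\to M_g$. Its tautological ring $R^*(C_g^n)$ is generated by the diagonals $\Delta_{ij}$, the relative canonical classes $K_i$, and the classes $\kappa_m=\pi_*K^{m+1}$. In particular $\kappa_0=2g-2$. The space of curves with rational tails has a proper birational map $\rho:M_{g,n}^{rt}\to C_g^n$.

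The tautological rings of both spaces vanish above degree $g-2+n$ and are one-dimensional in that degree [Lo1, Fa, FP]. Two descriptions of them have been proposed.

* **Faber's Gorenstein conjecture** [Fa]: the pairing into degree $g-2+n$ is perfect.
* **Pixton's conjecture** [Pi1]: the 3-spin relations, proved in [PPZ, Ja], span all relations. It is also made for stable curves and curves of compact type, and is studied both in Chow and in cohomology (see [CLS]).

### Previous results

The Gorenstein conjecture holds for $n=0$, $g\le23$ (Faber), and for $g=2$ and all $n$ [Ta]. Petersen, Tavakol and Yin [PTY] state that it holds for all $n$ when $g\le4$. They predict that it fails for $(g,n)=(5,8)$, for the local systems $V_{2,2,2,2}$ and $V_{3,2,2,1}$.

Pixton [Pi2] recently disproved it for $M_{25}$ by a computer search. He also reports machine computations for $g=27,29$ and for some pointed spaces, such as $M_{20,1}$ and $M_{17,2}^{rt}$. I know of no earlier result covering infinitely many genera. The stable and compact type analogues were already known to fail; see [Ca, CLS] and the work of Petersen and Tommasi cited there.

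Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt [CK+] proved that the 3-spin relations are incomplete in the cohomology of $\overline M_{g,n}$ for $g+n\ge16$. Their basic relation is supported on curves with a non-separating node, so it restricts to zero on the compact type and rational tails loci. They also report a counterexample in Chow proposed by OpenAI, with $g=10^{60}$ and $n=3\binom g3$. I have not seen that manuscript. Its value of $n$ suggests that it may overlap with Section 3 below.

### New results

Put
$$\delta_{ij}=\Delta_{ij}-\frac{K_i+K_j}{\kappa_0}+\frac{\kappa_1}{\kappa_0^2},\qquad \gamma_{123}=\pi_{0*}(\delta_{01}\delta_{02}\delta_{03})\in R^2(C_g^3),$$
where $\pi_0$ forgets the point $0$. This is the Gross–Schoen cycle. Its powers are
$$\gamma_k=\gamma_{123}\,\gamma_{456}\cdots\gamma_{3k-2,3k-1,3k}\in R^{2k}(C_g^{3k}).$$

**Theorem A.** *Suppose that $g\ge4$ and $n\ge3g-3$, or that $g=5$ and $n\ge8$. Then the tautological rings of $C_g^n$ and $M_{g,n}^{rt}$ are not Gorenstein, either in Chow or in cohomology. For $(g,n)=(5,8)$ the failure occurs for both $V_{2,2,2,2}$ and $V_{3,2,2,1}$.*

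**Theorem B.** *The class $\rho^*\gamma_k$ is not in the span of the 3-spin relations if $k\le\binom g3$. It vanishes in cohomology if $k\ge4g-4$. The 3-spin relations are incomplete in the cohomology of*

1. *$M_{g,n}^{rt}$, for all $g\ge6$ and $n\ge12g-12$;*
2. *$M_{g,n}^{ct}$, for all $g\ge8$ and $n\ge18g-15$.*

Theorem A proves the genus five prediction of [PTY]. Together with the cases $g\le3$ of [Ta, PTY], it shows that the Gorenstein conjecture holds for all $n$ exactly when $g\le3$.

Theorem A **contradicts the genus four statement of [PTY]**. I have not located the step at fault there. The disagreement rests only on Section 2 and on the $3\times3$ computation in Section 5, which is given in full. Remark 9 gives an independent consistency check.

I do not treat $n=0$, and I do not prove that $\gamma_k$ vanishes in Chow. In the ranges of Theorem B, either Pixton's conjecture fails in Chow or the cycle class map is not injective on the tautological ring.

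### Method

Garcia-Failde and Zagier [GZ] prove that Faber's socle functional is compatible with a family of tautological relations in three steps. They form a generating series with infinitesimal coefficients. They sum the operators $(\frac1y\frac d{dy})^r$ by a substitution $w^2=y^2+2A$. They then remove the remaining term by antisymmetry.

In Section 3 a similar substitution appears for a different functional, with values in an exterior algebra. This functional leads to Theorem B and detects the classes $\gamma_k$. Theorem A needs an evaluation of these classes on groups of commuting Dehn twists. That computation borrows from abelian cycles [CF], tropical Ceresa classes [CEL] and the adjoint construction of [CP].

## 2. Twisted classes

The formalism of this section is due to Morita, Kawazumi and Looijenga; see [KM, Lo2, PTY]. Signs written $\pm$ play no role.

Let $H=R^1\pi_*\mathbb Q$, identified with its dual by the intersection form $\omega$. Let $V_\lambda$ be the irreducible representation of $\mathrm{Sp}(H)$ with highest weight $\lambda$. We identify the cohomology of $M_g$ with that of the mapping class group $\Gamma_g$.

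Since $K$ has nonzero degree on the fibres, $\pi^*$ is injective with any rational local coefficients. Hence there is a class $\xi\in H^1(C_g;H^\vee)$ that restricts to the identity on each fibre. We normalize it uniquely by $\pi_*(K\xi)=0$.

By Leray–Hirsch, after any base change and with any local coefficients from the base, each class on the curve is uniquely of the form
$$c_0+\langle c_1,\xi\rangle+c_2K,\tag{1}$$
with the $c_i$ on the base. Such a class is determined by its pushforwards after multiplication by $1$, $\xi$ and $K$. Iterating (1), the map
$$H^k(M_g;H^{\otimes n})\to H^{k+n}(C_g^n),\qquad c\mapsto[c]:=\langle c,\xi_1\cdots\xi_n\rangle,$$
is injective. Define
$$\mu=\pi_*(\xi^3)\in H^1(M_g;\Lambda^3H),\qquad \nu=\pi_*(K\xi^2)\in H^2(M_g;\Lambda^2H).$$

**Lemma 1.** *In cohomology, $\delta_{12}=\pm\omega(\xi_1,\xi_2)$ and $\gamma_k=\pm[\mu^{\otimes k}]$. The contraction of $\mu$ with $\omega$ is zero. If $P:H^{\otimes(3k+2l)}\to H^{\otimes n}$ is $\mathrm{Sp}(H)$-equivariant, then $[P(\mu^{\otimes k}\otimes\nu^{\otimes l})]$ is tautological.*

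*Proof.* Multiply $\delta_{12}$ by $1$, $\xi_2$, $K_2$ and push forward along the second point. The results are $0$, $\xi_1$, $0$. The same holds for $\pm\omega(\xi_1,\xi_2)$. This gives the first formula, and the second follows.

The restriction of $\delta_{12}$ to the diagonal is a combination of $K$ and $\kappa_1$. So $\pi_*(\omega(\xi,\xi)\xi)=0$.

By Weyl's first fundamental theorem, every invariant multilinear form is a combination of complete contractions. The last class is therefore a pushforward of a polynomial in the $\delta_{ij}$, the $K_i$ and $\kappa_1$. ∎

**Lemma 2.** *Let $c\in H^k(M_g;H^{\otimes n})$ be nonzero, with $[c]$ tautological. Put $k'=2g-4-k$. Suppose that $c$ takes values in a sum of representations $V_\lambda$, each satisfying $\lambda_1>k'$ or $|\lambda|>3k'$. Then for every $N\ge n$, the tautological rings of $C_g^N$ and $M_{g,N}^{rt}$ are not Gorenstein, in Chow or in cohomology.*

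*Proof.* The ring $R^*(C_g^n)$ is spanned by monomials
$$\beta=\kappa\cdot\prod_S\Delta_SK_S^{j_S}.\tag{2}$$
Here $S$ runs over the blocks of a partition of $\{1,\dots,n\}$, $\Delta_S$ is the small diagonal of the block, and $\kappa$ is a monomial in $\kappa_1,\kappa_2,\dots$.

Suppose $\beta$ has degree complementary to $[c]$. Up to sign, the pushforward of $[c]\beta$ to $M_g$ is the contraction of $c$ with
$$\kappa\cdot\bigotimes_S\pi_*(K^{j_S}\xi^{|S|})\in H^{k'}(M_g;H^{\otimes n}).$$
The factor indexed by $S$ has degree $e_S=2j_S+|S|-2$ and takes values in $\Lambda^{|S|}H$.

* If $e_S<0$, the factor vanishes.
* If $e_S=0$, it is the invariant tensor $\omega$.
* If $e_S\ge1$, then $|S|\le3e_S$.

So the product takes values in a tensor product of at most $k'$ exterior powers, of total degree at most $3k'$. Every constituent $V_\lambda$ of this has $\lambda_1\le k'$ and $|\lambda|\le3k'$. By Schur's lemma the contraction with $c$ is zero.

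Pullback to $C_g^N$ or $M_{g,N}^{rt}$ is injective, and the corresponding pushforwards preserve tautological classes. So the pullback of $[c]$ is nonzero, and its products with tautological classes of complementary degree push forward to zero in $H^{2g-4}(M_g)$. Finally, the one-dimensional top tautological Chow group injects into $H^{2g-4}(M_g)$ under pushforward, because it is detected by $\lambda_g\lambda_{g-1}$ [Lo1, Fa, FP]. ∎

## 3. A functional that kills the 3-spin relations

### 3.1. Formal classes

Let $D_n$ be the free $\mathbb Q[\kappa_0^{\pm1}]$-module on the monomials (2). It is a ring, with the usual rules
$$\Delta_{ij}\Delta_{jk}=\Delta_{ij}\Delta_{ik},\qquad\Delta_{ij}K_i=\Delta_{ij}K_j,\qquad\Delta_{ij}^2=-\Delta_{ij}K_i.\tag{3}$$
The pushforward $D_n\to D_{n-1}$ is $D_{n-1}$-linear. It sends $\Delta_{in}$ to $1$ and $K_n^j$ to $\kappa_{j-1}$, where $\kappa_{-1}=0$.

In a fixed degree, the monomials (2) are linearly independent in $H^*(C_h^n)$ for all large $h$. This is Looijenga's theorem [Lo2], combined with the stable independence of the $\kappa$ classes [Mi, Mo]. It gives the following.

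> **Transfer principle.** Two elements of $D_n$ are equal if, with $\kappa_0=2h-2$, they have the same class in $H^*(C_h^n)$ for infinitely many $h$.

Let $T_n$ be the free $\mathbb Q[\kappa_0^{\pm1}]$-module on stable rooted trees with $n$ legs, decorated with $\psi$ classes and with $\kappa$ classes of positive degree. The root stands for the genus $g$ component, and the other vertices have genus $0$. Setting $\kappa_0=2g-2$ gives the strata algebra of $M_{g,n}^{rt}$. The standard rules for products and for forgetful and gluing maps [GP] involve $g$ only through $\kappa_0$, so they are defined on $T_n$.

The usual formulas also define $\rho^*:D_n\to T_n$. Modulo trees with an edge, $\psi_i$ equals $\rho^*K_i$, and the $m$-th kappa class of $M_{g,n}^{rt}$ equals $\rho^*(\kappa_m+\sum_iK_i^m)$. Hence $T_n$ is spanned by elements
$$\rho^*\theta_0\qquad\text{and}\qquad \mathrm{gl}_{S*}(\theta'\otimes\theta'').\tag{4}$$
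Here $\theta_0\in D_n$, the map $\mathrm{gl}_S$ attaches a rational tail carrying the markings $S$, $\theta'\in T_{n-|S|+1}$, and $\theta''$ is a genus $0$ strata class.

Define $\rho_*:T_n\to D_n$ inductively by
$$\rho_*\rho^*\theta_0=\theta_0,\qquad \rho_*\mathrm{gl}_{S*}(\theta'\otimes\theta'')=\Big(\int\theta''\Big)\,\Delta_S\cdot\rho_*\theta'.\tag{5}$$
These formulas compute the geometric pushforward in every genus. By the transfer principle, $\rho_*$ is well defined, satisfies the projection formula, and commutes with forgetful pullbacks and pushforwards.

### 3.2. The functional

Fix $g$. Let $B$ be the exterior algebra on degree one generators $m_{ijk}$, for $1\le i<j<k\le g$. Extend the notation antisymmetrically in the indices.

Let $F$ be the free $B$-module with basis $1$, $a_1,\dots,a_g$, $b_1,\dots,b_g$, $p$. The $a_i$ and $b_i$ have degree $1$, and $p$ has degree $2$. Define a graded-commutative $B$-bilinear product with unit $1$ by
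$$a_ib_j=\begin{cases}p&i=j,\\0&i\ne j,\end{cases}\qquad a_ia_j=\sum_km_{ijk}b_k,\qquad b_ib_j=pa_i=pb_i=p^2=0.$$
It is associative: $(a_ia_j)a_l=-m_{ijl}\,p=a_i(a_ja_l)$, and all other triple products of basis elements different from $1$ vanish.

Let $\int:F\to B$ be the coefficient of $p$. The pairing $\int xx'$ is perfect, and its diagonal element is
$$\Delta=p\otimes1+1\otimes p+\sum_i(b_i\otimes a_i-a_i\otimes b_i)\in F\otimes_BF.$$
As in any Frobenius algebra, $\Delta\cdot(x\otimes1)=\Delta\cdot(1\otimes x)$. The multiplication map sends $\Delta$ to $(2-2g)p$. So the relations (3) hold, and we obtain $S_n$-equivariant ring homomorphisms
$$\phi:D_n\to F^{\otimes n},\qquad\Delta_{ij}\mapsto\Delta_{ij},\quad K_i\mapsto(2g-2)p_i,\quad\kappa_0\mapsto2g-2,\quad\kappa_{>0}\mapsto0.$$
They turn pushforward into $\int$ on the last factor. Put
$$\mathrm{ev}=\phi\circ\rho_*:T_n\to F^{\otimes n}.$$

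Give $a_i$, $b_i$, $m_{ijk}$, $p$ the *weights* $1$, $-1$, $3$, $0$. The product is homogeneous, and the image of $\phi$ has weight zero. An element of weight zero in $F^{\otimes n}$ has degree at most $2n$. So by (5), ev kills any decoration exceeding the dimension of its vertex, and it does not matter whether such decorations are set to zero in the strata algebra.

**Lemma 3.** *We have $\phi(\gamma_k)\ne0$ for $k\le\binom g3$.*

*Proof.* We have $\phi(\delta_{12})=\sum_i(b_i\otimes a_i-a_i\otimes b_i)$, and hence
$$\phi(\gamma_{123})=\pm\sum_{i,j,l}m_{ijl}\,b_i\otimes b_j\otimes b_l.$$
Up to sign, every product of $k$ distinct generators of $B$ therefore occurs as a coefficient of $\phi(\gamma_k)$. ∎

### 3.3. The relations

For $A\in\{0,1\}^n$, write $|A|=\sum A_i$. In [PPZ], explicit strata classes $\mathcal R^d_{g,A}$ of codimension $d$ are defined as sums over graphs. They are identically zero unless $g-1+|A|-3d$ is even. Their rational tails parts depend on $g$ only through its parity. They vanish in cohomology when
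$$3d>g-1+|A|.\tag{6}$$

The *3-spin relations* are spanned by the classes obtained as follows. Take $\mathcal R^d_{g',A}$, in any genus $g'$, satisfying (6). Multiply it by a strata class and push forward along a forgetful map. Then insert the result at one vertex of a stable graph, with arbitrary strata classes at the other vertices. To restrict to $M^{rt}_{g,n}$ or $M^{ct}_{g,n}$, discard the graphs that are not of that type.

We use the main formula of [PPZ]. Witten's 3-spin cohomological field theory has basis $e_0,e_1$, unit $e_0$, and antidiagonal metric. Its shift by $\tau e_1$ is
$$W^\tau_{g,n}(e_{A_1},\dots,e_{A_n})=2^g\sum_d(\tau/3)^{(g-1+|A|-3d)/2}\,1728^{-d}\,\mathcal R^d_{g,A}.$$
By the definition of a shift, pushing forward an extra insertion $e_1$ gives $\partial_\tau W^\tau$.

Put $\Omega^d_{g,A}=288^{-d}\mathcal R^d_{g,A}$, and let $\pi$ forget the last marking. The unit axiom, the shift identity and the splitting axiom give, in cohomology,
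$$\Omega^d_{g,(A,0)}=\pi^*\Omega^d_{g,A},\qquad\pi_*\Omega^{d+1}_{g,(A,1)}=(g-1+|A|-3d)\,\Omega^d_{g,A},\tag{7}$$
$$\mathrm{gl}_S^*\,\Omega^d_{g,A}=\sum_{i\in\{0,1\}}\ \sum_{d'+d''=d}\Omega^{d'}_{g,(A_{S^c},i)}\otimes\Omega^{d''}_{0,(A_S,1-i)}.\tag{8}$$
These hold in all genera of the same parity as $g$, with $g-1=\kappa_0/2$. By the transfer principle we may use them inside $\rho_*$, and hence inside ev.

The substitution in the proof of the next lemma resembles the one in [GZ].

**Lemma 4.** *If $A=(1,\dots,1)$ has length $n$ and $3d>g-1+n$, then $\mathrm{ev}(\Omega^d_{g,A})=0$.*

*Proof.* The graded symmetric algebra of the $B$-module $F$ is
$$B\otimes\mathbb Q[o,p]\otimes\Lambda(a_1,\dots,a_g,b_1,\dots,b_g),$$
where $o$ stands for the basis vector $1\in F$. For all $n$ and $d$, the tensor $\mathrm{ev}(\Omega^d_{g,(1^n)})$ is $S_n$-invariant. So it is determined by its image $z_{n,d}$ in this algebra.

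*The generating series.* Put
$$Z(y)=\sum_{n,d\ge0}\frac{z_{n,d}}{n!}\,y^{\,g-1+n-3d}.$$
Only even powers of $y$ occur. We must show that no negative power occurs.

*The substitution.* On invariant $n$-tensors, integration over the last factor corresponds to $\frac1n\partial_p$. So (7) says that $\partial_pZ=\frac1y\partial_yZ$. With $Z_0=Z|_{p=0}$, we get
$$Z(y)=\sum_{s\ge0}\frac{p^s}{s!}\Big(\frac1y\frac d{dy}\Big)^sZ_0(y)=Z_0(w),\qquad w^2=y^2+2p,\tag{9}$$
where $w=y+p/y+\cdots$. This is an identity of power series in $p$, separately for each monomial in $m,o,a,b$.

*Antisymmetry.* Consider a monomial of $Z_0$ with $k$ factors $m$, $r$ factors $o$, $q$ factors $a$ and $t$ factors $b$. Its length, degree and weight give
$$n=r+q+t,\qquad2d=k+q+t,\qquad t=q+3k.$$
Hence $3d-n=t-r$, and the exponent of $w$ is $g-1+r-t$. The $b_i$ anticommute, so $t\le g$ and the exponent is at least $-1$. It is even, so it is at least $0$.

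Thus each coefficient of $Z_0(w)$ is a polynomial in $w^2=y^2+2p$. By (9), $Z$ contains no negative power of $y$. ∎

**Proposition 5.** *The map* ev *kills every 3-spin relation on $M^{rt}_{g,n}$.*

*Proof.* We first show, by induction on $n$, that $\mathrm{ev}(\theta\cdot\Omega^d_{g,A})=0$ for all $\theta\in T_n$ whenever (6) holds. It suffices to treat the two types in (4).

Let $\theta=\rho^*\theta_0$. By the projection formula we may assume $\theta=1$. If some $A_i=0$, use the first identity of (7) and induction. Otherwise use Lemma 4.

Let $\theta=\mathrm{gl}_{S*}(\theta'\otimes\theta'')$. By (8) and (5), $\mathrm{ev}(\theta\cdot\Omega^d_{g,A})$ is a sum of terms
$$\Big(\int\theta''\,\Omega^{d''}_{0,(A_S,1-i)}\Big)\cdot\phi(\Delta_S)\cdot\mathrm{ev}\big(\theta'\,\Omega^{d'}_{g,(A_{S^c},i)}\big).$$
If $3d''>|A_S|-i$, the integral vanishes by (6) in genus $0$. Otherwise $3d'>g-1+|A_{S^c}|+i$, and the last factor vanishes by induction.

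Since ev commutes with forgetful pushforward, it also kills the pushforwards of these products. By (5), it kills the result of inserting such a pushforward at the root of a tree. A relation inserted at a genus $0$ vertex is zero in cohomology, so it makes an integral in (5) vanish. ∎

## 4. Proof of Theorem B

We have $\mathrm{ev}(\rho^*\gamma_k)=\phi(\gamma_k)$. By Lemma 3 and Proposition 5, $\rho^*\gamma_k$ is not a 3-spin relation for $k\le\binom g3$. The same holds after adding markings, which only tensors $\phi(\gamma_k)$ with copies of $1$.

The virtual cohomological dimension of $\Gamma_g$ is $4g-5$ [Har]. So $\mu^{\otimes k}\in H^k(M_g;H^{\otimes3k})$ is zero for $k\ge4g-4$. By Lemma 1, $\gamma_k$ then vanishes in cohomology. Since $4g-4\le\binom g3$ for $g\ge6$, part 1 follows.

For part 2, let $J\to M_g^{ct}$ be the universal Jacobian, which is an abelian scheme. The map $x\mapsto(2g-2)x-K$ extends to a morphism $\alpha:M_{g,1}^{ct}\to J$ (see [Ha2]). Let $P$ be the first Chern class of the rigidified Poincaré bundle on $J\times J$. All products are over $M_g^{ct}$. Define $c\in H^4(J^3)$ as the pushforward of
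$$\prod_{i=1}^3(\alpha\times\mathrm{pr}_i)^*P$$
along $M_{g,1}^{ct}\times J^3\to J^3$.

Pullback by multiplication by $N$ on any one factor of $J^3$ multiplies $c$ by $N$. So the restriction of $c$ to a fibre lies in $H^1\otimes H^1\otimes H^1$. It has degree $4$, so it is zero.

Thus $c$ lies in the first step of the Leray filtration over $M_g^{ct}$. The product of $k$ copies of $c$ on $J^{3k}$ lies in the $k$-th step. It vanishes for $k=6g-5$, since the base has real dimension $6g-6$.

Pull this vanishing back to $M_{g,3k}^{ct}$, using $\alpha$ at each marking. The class $c$ pulls back to $\pi_{0*}(P_{01}P_{02}P_{03})$, where $P_{0i}$ is the pullback of $P$ by $\alpha$ at the markings $0$ and $i$. On the rational tails locus, the Deligne pairing gives
$$\pm P_{0i}=\rho^*\big(\kappa_0^2\Delta_{0i}-\kappa_0(K_0+K_i)+\kappa_1\big)=\kappa_0^2\,\rho^*\delta_{0i}.$$
So $\pm P_{0i}$ is represented by this expression plus boundary divisors that are not of rational tails type.

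We obtain a cohomological relation on $M_{g,3k}^{ct}$ whose rational tails part has image $\pm\kappa_0^{6k}\phi(\gamma_k)$ under ev. For $g\ge8$ we have $6g-5\le\binom g3$, so this image is nonzero. By Proposition 5, neither this relation nor its pullbacks to more markings are 3-spin relations. ∎

## 5. Three commuting multitwists in genus four

Let $\Sigma$ be a closed oriented surface of genus $g$, and write $H=H^1(\Sigma)$. If a subgroup of $\Gamma_g$ fixes $w\in\Lambda^3H$, then $\langle\mu,w\rangle$ restricts to a homomorphism from that subgroup to $\mathbb Q$. We write its value at $t$ as $\mu(t)(w)$. It is an integral over the mapping torus of $t$.

### 5.1. The surface

Orient the nine edges $e=(i,j)$ of the graph $K_{3,3}$ from the first set of vertices to the second. Build a surface $\Sigma$ of genus $4$ from a pair of pants for each vertex and a cylinder for each edge. Each cylinder has coordinates $(r,\theta)\in[0,1]\times\mathbb R/\mathbb Z$ and orientation $dr\wedge d\theta$. In the formulas below we replace $r$ by a smooth function equal to $0$ and $1$ near the two ends.

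Functions on edges are $3\times3$ matrices, and we multiply them entrywise. They give two kinds of cohomology classes.

* Any matrix $f$, viewed as a *cochain*, gives the closed form $\hat f$ that is $f_e\,dr$ on the cylinders and $0$ on the pants.
* A *flow* is a matrix $x$ with zero row and column sums. The forms $x_e\,d\theta$ on the cylinders extend to closed forms $\eta_x$ on the pants, linearly in $x$.

Each pair of pants has an orientation-reversing reflection that acts by $\theta\mapsto-\theta$ near its boundary. By averaging, choose the $\eta_x$ anti-invariant under it. Then $\int\eta_x\wedge\eta_y=0$ on each pair of pants. So for flows $x,y$ and a cochain $f$,
$$\omega(x,y)=0,\qquad\omega(f,x)=\sum_ef_ex_e.$$

Fix a cochain $f$ with nonzero class. Let $U\subset H$ be spanned by $f$ and the flows $x$ with $\sum_ef_ex_e=0$. Then $U$ is isotropic.

An integer matrix $t$ defines a multitwist, twisting $t_e$ times along the cylinder $e$. Suppose that for each flow $x\in U$ we can write
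$$t_ex_e=h(x)f_e+\varphi_x(\text{head of }e)-\varphi_x(\text{tail of }e),\tag{10}$$
where the number $h(x)$ and the function $\varphi_x$ on vertices are linear in $x$. Let $\bar\varphi_x(e)$ be the average of $\varphi_x$ at the two ends of $e$.

**Lemma 6.** *For flows $x,y\in U$, the multitwist $t$ fixes $f\wedge x\wedge y$, and*
$$\mu(t)(f\wedge x\wedge y)=\pm\sum_ef_e\big(\bar\varphi_x(e)\,y_e-\bar\varphi_y(e)\,x_e\big).\tag{11}$$

*Proof.* Build the mapping torus over $\tau\in\mathbb R/\mathbb Z$ by gluing the head of each cylinder to its pair of pants using the angle $\theta+t_e\tau$. Let $\hat x$ be the form that is $\eta_x$ on the pants and $x_e(d\theta+t_er\,d\tau)$ on the cylinders. Extend $\varphi_x$ to be constant on the pants and linear in $r$ on the cylinders.

By (10), $d\hat x=(h(x)\hat f+d\varphi_x)\wedge d\tau$. So on the infinite cyclic cover the forms
$$s_f=\hat f,\qquad s_x=\hat x-\varphi_x\,d\tau+h(x)\,\tau\hat f$$
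are closed. The deck transformation fixes $s_f$ and sends $s_x$ to $s_x+h(x)s_f$. Hence $t$ preserves $U$ and fixes $f\wedge x\wedge y$.

These forms define a class $s$ of degree one with coefficients in $U^\vee$. It agrees with $\xi|_U$ on the fibre, so it differs from $\xi|_U$ by a class from the base. Therefore $\pi_*(s^3)-\mu|_U$ is a sum of terms containing $\pi_*(\xi^2)|_U=\omega|_U=0$. So we may compute with $s$.

The form $s_f\wedge s_x\wedge s_y$ vanishes on the pants. On the cylinder $e$ it equals
$$f_e\,(\varphi_xy_e-\varphi_yx_e)\,dr\wedge d\theta\wedge d\tau.$$
Integrating gives (11). ∎

### 5.2. The computation

Put
$$\mathbf 1=(1,1,1),\quad u=(1,0,-1),\quad v=(1,-2,1),\quad\ell=(2,-1,2),\quad\epsilon=(1,0,1).$$
The entrywise products and dot products that we need are
$$\ell v=2\cdot\mathbf 1,\quad\ell u=2u,\quad uv=u,\quad uu=\epsilon,$$
$$\mathbf 1\cdot u=\epsilon\cdot u=v\cdot u=0,\qquad\mathbf 1\cdot\epsilon=u\cdot u=2.$$

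Take the cochain $f=u\otimes u$. Its class is nonzero, since it pairs nontrivially with the flow $u\otimes u$. The flows in $U$ have the basis
$$x_0=v\otimes v,\qquad x_1=v\otimes u,\qquad x_2=u\otimes v.$$
Take the commuting multitwists
$$t_0=\ell\otimes\ell,\qquad t_1=\ell\otimes u,\qquad t_2=u\otimes\ell.$$
The entrywise products $t_ix_j$ are as follows.

| | $x_0$ | $x_1$ | $x_2$ |
|---|---|---|---|
| $t_0$ | $4\,\mathbf 1\otimes\mathbf 1$ | $4\,\mathbf 1\otimes u$ | $4\,u\otimes\mathbf 1$ |
| $t_1$ | $2\,\mathbf 1\otimes u$ | $2\,\mathbf 1\otimes\epsilon$ | $2f$ |
| $t_2$ | $2\,u\otimes\mathbf 1$ | $2f$ | $2\,\epsilon\otimes\mathbf 1$ |

A matrix $\mathbf 1\otimes q$ is a coboundary with $\bar\varphi=\frac12\mathbf 1\otimes q$. A matrix $q\otimes\mathbf 1$ is a coboundary with $\bar\varphi=-\frac12q\otimes\mathbf 1$. So (10) holds, with the following values of $\bar\varphi$.

| | $x_0$ | $x_1$ | $x_2$ |
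|---|---|---|---|
| $t_0$ | $2\,\mathbf 1\otimes\mathbf 1$ | $2\,\mathbf 1\otimes u$ | $-2\,u\otimes\mathbf 1$ |
| $t_1$ | $\mathbf 1\otimes u$ | $\mathbf 1\otimes\epsilon$ | $0$ |
| $t_2$ | $-u\otimes\mathbf 1$ | $0$ | $-\epsilon\otimes\mathbf 1$ |

We also have $fx_0=u\otimes u$, $fx_1=u\otimes\epsilon$ and $fx_2=\epsilon\otimes u$. Put
$$w_0=f\wedge x_1\wedge x_2,\qquad w_1=f\wedge x_0\wedge x_2,\qquad w_2=f\wedge x_0\wedge x_1.$$
Formula (11) gives
$$\big(\mu(t_i)(w_j)\big)_{i,j}=\pm\begin{pmatrix}16&0&0\\0&4&0\\0&0&-4\end{pmatrix}.\tag{12}$$
Indeed, every term of an off-diagonal entry contains $\mathbf 1\cdot u$ or $\epsilon\cdot u$. The diagonal entries are $4$, $1$ and $-1$ times $(\mathbf 1\cdot\epsilon)(u\cdot u)$.

Call a tensor *traceless* if all its contractions with $\omega$ vanish.

**Proposition 7.** *In genus four, the traceless part of $\mu^{\otimes3}\in H^3(M_4;H^{\otimes9})$ is nonzero.*

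*Proof.* Pull back to $\mathbb Z^3$ using $t_0,t_1,t_2$, and pair with the invariant tensor $w_0\otimes w_1\otimes w_2$. This tensor is traceless because $U$ is isotropic. By (12), the result is the product of three linearly independent classes in $H^1(\mathbb Z^3;\mathbb Q)$, which is nonzero. ∎

## 6. Proof of Theorem A

### 6.1. All genera $g\ge4$

**Proposition 8.** *For $g\ge4$, the class $\mu^{\otimes(g-1)}$ has a nonzero isotypic component of some type $V_\lambda$ with $\lambda_1\ge g-2$.*

*Proof.* Attach $g-4$ handles to $\Sigma$ inside a pair of pants adjacent to the edge $(1,1)$. Then
$$H=H^1(\Sigma)\oplus\bigoplus_{i=1}^{g-4}\langle a_i,b_i\rangle$$
is an orthogonal sum, with $\omega(a_i,b_i)=1$. The multitwists $t_j$ fix the $a_i$ and $b_i$. Formula (12) still holds, since we may pull back the forms of Lemma 6 under the degree one map that collapses the handles.

Let $c_0$ be the core of the cylinder $(1,1)$. Choose disjoint curves $c_1,\dots,c_{g-4}$ in the enlarged pair of pants so that $c_{i-1}$ and $c_i$ bound a two-holed torus containing the $i$-th handle. Let $\beta_i=T_{c_{i-1}}T_{c_i}^{-1}$ be the bounding pair map. All the twist curves are disjoint, so the $t_j$ and $\beta_i$ define a homomorphism $\mathbb Z^{g-1}\to\Gamma_g$.

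The $\beta_i$ act trivially on $H$. The first table shows that $h(x_0)=0$ for each $t_j$, so the $t_j$ fix $x_0$. Hence $\mathbb Z^{g-1}$ fixes $w_0,w_1,w_2$ and
$$w_i'=x_0\wedge a_i\wedge b_i\qquad(1\le i\le g-4).$$

On the Torelli group, $\mu$ is the triple cup product of the mapping torus, which is the Johnson homomorphism modulo $H\wedge\omega$. Johnson's formula [Jo] gives $\mu(\beta_i)\equiv\pm[c_0]\wedge\omega_i$ modulo $H\wedge\omega$, where $\omega_i$ is the intersection form of the $i$-th handle. Since $\mu$ is traceless by Lemma 1,
$$\mu(\beta_i)=\pm[c_0]\wedge\Big(\omega_i-\frac{\omega}{g-1}\Big).$$

Both $\omega_i$ and $\omega$ vanish on $U$, so $\mu(\beta_i)(w_j)=0$. The period of $x_0$ on $c_0$ is $\pm1$. So, up to signs of rows, the matrix $(\mu(\beta_i)(w_j'))$ is $I-\frac1{g-1}\mathbf J$, where $\mathbf J$ is the all-ones matrix of size $g-4$. Its determinant is $3/(g-1)\ne0$.

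Together with (12), this shows that the $g-1$ classes $\langle\mu,w_j\rangle$ and $\langle\mu,w_i'\rangle$ form a basis of $H^1(\mathbb Z^{g-1};\mathbb Q)$. So $\mu^{\otimes(g-1)}$ pairs nontrivially with
$$w=w_0\otimes w_1\otimes w_2\otimes w_1'\otimes\cdots\otimes w_{g-4}'.$$

Extend $x_0,x_1,x_2,f$ and the $a_i,b_i$ to a symplectic basis. Consider the one-parameter subgroup of $\mathrm{Sp}(H)$ with weight $1$ on $x_0$, weight $-1$ on its dual vector, and weight $0$ on the other basis vectors. The tensor $w$ has weight $g-2$. The weights of this subgroup on $V_\lambda$ are at most $\lambda_1$. So $w$ lies in the sum of the isotypic components with $\lambda_1\ge g-2$. ∎

Let $c$ be the component given by Proposition 8. By Lemma 1, $[c]$ is tautological. We have $k=g-1$ and $k'=g-3<\lambda_1$. Lemma 2 now proves Theorem A for $g\ge4$ and $n\ge3g-3$.

### 6.2. Genus five with eight points

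Let $\lambda$ be $(2,2,2,2)$ or $(3,2,2,1)$. We show that the $V_\lambda$-component of $\mu\otimes\mu\otimes\nu\in H^4(M_5;H^{\otimes8})$ is nonzero. Here $k'=2$ and $|\lambda|=8>3k'$, so Lemmas 1 and 2 then finish the proof.

We use Weyl's decomposition of the traceless part of $H^{\otimes n}$ as $\bigoplus V_\lambda\otimes\sigma_\lambda$. The sum runs over partitions of $n$ with at most $g$ rows, and $\sigma_\lambda$ is the corresponding representation of $S_n$. From now on, unprimed symbols refer to genus four. Let $E\subset H^{\otimes8}$ be the $V_\lambda$-isotypic part.

**Step 1: $\mu^{\otimes3}$ is nonzero on $E\otimes H$.**

Let $c\ne0$ be the traceless part of $\mu^{\otimes3}$. The subgroup $S_3\wr S_3\subset S_9$ acts on $c$ by the sign character. The $\mathrm{GL}_4$-representation $\Lambda^3(\Lambda^3\mathbb Q^4)$ is irreducible of type $(3,2,2,2)$. By Schur–Weyl duality, $c$ has type $\sigma_{3,2,2,2}$.

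The restriction of this representation to $S_8$ is $\sigma_{2,2,2,2}\oplus\sigma_{3,2,2,1}$. The Jucys–Murphy element $\sum_{j<9}(j\,9)$ acts on the two summands by $2$ and $-2$.

Suppose that $c$ had only one of these two components. Since $S_3\wr S_3$ is transitive, we would have $\sum_{j\ne i}(i\,j)\,c=\pm2c$ for every $i$, with the same sign. Summing over $i$ gives $\sum_{i<j}(i\,j)\,c=\pm9c$. But this central element acts by the sum of the contents of $(3,2,2,2)$, which is $-6$. So both components are nonzero, which proves Step 1.

**Step 2: attaching a handle.**

Let $Y\to C_4$ be the unit circle bundle of the relative tangent bundle. Over $Y$, the genus four family $X$ has a section $\sigma$ with trivialized normal bundle. Replace a disc around $\sigma$ by a fixed one-holed torus. This gives a genus five surface bundle $\pi':X'\to Y$ and a collapse map $q:X'\to X$.

Comparing the vertical tangent bundles on the handle gives $K'=q^*K+2[\sigma']$, where $\sigma'$ is a constant section in the handle. Hence, for any class $\theta$ on $X$,
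$$\pi'_*(K'\,q^*\theta)=\pi_*(K\theta)+2\sigma^*\theta.$$

Put $z=\sigma^*\xi$. On the summand $H\subset H'$, the normalization $\pi'_*(K'\xi')=0$ forces $\xi'=q^*(\xi-z/4)$. So, on tensors from $H$, the class $\mu'$ equals $\mu$ up to terms containing $\omega$, and
$$\nu'=\nu+\Big(\frac6{16}+2\cdot\frac9{16}\Big)z^2=\nu+\frac32z^2.$$

The subspace $E$ is traceless and lies in the $V_\lambda$-isotypic part of $H'^{\otimes8}$. The restriction of $\mu'\otimes\mu'\otimes\nu'$ to $E$ is therefore the pullback to $Y$ of
$$\Theta=\Big(\mu\otimes\mu\otimes\big(\nu+\tfrac32\xi^2\big)\Big)\Big|_E\in H^4(C_4;E^\vee).$$

**Step 3: this pullback is nonzero.**

Otherwise the Gysin sequence gives $\Theta=K\Theta_1$, with $\Theta_1\in H^2(C_4;E^\vee)$. Write $\Theta_1$ in the form (1). Then $c_2\in H^0(M_4;E^\vee)=0$ and $c_1\in H^1(M_4;E^\vee\otimes H)$.

By Johnson's theorem, in the form given in [Ha1], the only irreducible $V$ with $H^1(\Gamma_g;V)\ne0$ for $g\ge3$ is $V_{1,1,1}$. The constituents of $E^\vee\otimes H$ correspond to partitions of $7$ or $9$, so $c_1=0$.

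Thus $\Theta_1$ comes from $M_4$, and $\pi_*(\Theta\xi)=\Theta_1\,\pi_*(K\xi)=0$. On the other hand, the formula for $\Theta$ gives
$$\pi_*(\Theta\xi)=\pm\tfrac32\,\mu^{\otimes3}|_{E\otimes H}.$$
This contradicts Step 1, and Theorem A is proved. ∎

**Remark 9.** In genus four, the traceless part of $\gamma_3$ is represented by $\gamma_3$ plus tautological multiples of the $\delta_{ij}$. In $\phi(\delta_{ij})$ every term contains a factor $a$, and these multiples can be taken to involve only the other seven points. So the coefficients of the tensors built only from the $b_i$ are those of $\phi(\gamma_3)$, which is nonzero by Lemma 3. By Proposition 5, the 3-spin relations do not kill this class. By the proof of Lemma 2, the Gorenstein property would kill it. Thus, independently of Section 5, the Gorenstein property of $R^*(C_4^9)$ cannot follow from the 3-spin relations.

## References

* [Ca] S. Canning, *The tautological ring of $\overline M_{g,n}$ is rarely Gorenstein*, Geom. Topol. 29 (2025).
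* [CEL] D. Corey, J. Ellenberg, W. Li, *The Ceresa class: tropical, topological, and algebraic*, arXiv:2009.10824.
* [CF] T. Church, B. Farb, *Parameterized Abel–Jacobi maps and abelian cycles in the Torelli group*, J. Topol. 5 (2012).
* [CK+] S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, J. Schmitt, *A new tautological relation on $\overline M_{2,14}$ in cohomology*, arXiv:2611.17536.
* [CLS] S. Canning, H. Larson, J. Schmitt, *The Gorenstein property and Pixton's conjecture for compact type moduli*, arXiv:2607.02249.
* [CP] A. Collino, G. P. Pirola, *The Griffiths infinitesimal invariant for a curve in its Jacobian*, Duke Math. J. 78 (1995).
* [Fa] C. Faber, *A conjectural description of the tautological ring of the moduli space of curves*, in Moduli of Curves and Abelian Varieties, Vieweg, 1999.
* [FP] C. Faber, R. Pandharipande, *Relative maps and tautological classes*, J. Eur. Math. Soc. 7 (2005).
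* [GP] T. Graber, R. Pandharipande, *Constructions of nontautological classes on moduli spaces of curves*, Michigan Math. J. 51 (2003).
* [GZ] E. Garcia-Failde, D. Zagier, *A curious identity that implies Faber's conjecture*, arXiv, January 2021.
* [Ha1] R. Hain, *Torelli groups and geometry of moduli spaces of curves*, MSRI Publ. 28 (1995).
* [Ha2] R. Hain, *Normal functions and the geometry of moduli spaces of curves*, in Handbook of Moduli I, 2013.
* [Har] J. Harer, *The virtual cohomological dimension of the mapping class group of an orientable surface*, Invent. Math. 84 (1986).
* [Ja] F. Janda, *Relations on $\overline M_{g,n}$ via equivariant Gromov–Witten theory of $\mathbb P^1$*, Algebr. Geom. 4 (2017).
* [Jo] D. Johnson, *An abelian quotient of the mapping class group $\mathcal I_g$*, Math. Ann. 249 (1980); *A survey of the Torelli group*, Contemp. Math. 20 (1983).
* [KM] N. Kawazumi, S. Morita, *The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes*, Math. Res. Lett. 3 (1996).
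* [Lo1] E. Looijenga, *On the tautological ring of $M_g$*, Invent. Math. 121 (1995).
* [Lo2] E. Looijenga, *Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel–Jacobi map*, J. Algebraic Geom. 5 (1996).
* [Mi] E. Miller, *The homology of the mapping class group*, J. Differential Geom. 24 (1986).
* [Mo] S. Morita, *Characteristic classes of surface bundles*, Invent. Math. 90 (1987).
* [Pi1] A. Pixton, *Conjectural relations in the tautological ring of $\overline M_{g,n}$*, arXiv:1207.1918.
* [Pi2] A. Pixton, *The tautological ring of $M_{25}$ is not Gorenstein*, arXiv:2609.15949.
* [PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline M_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).
* [PTY] D. Petersen, M. Tavakol, Q. Yin, *Tautological classes with twisted coefficients*, arXiv:1705.08875.
* [Ta] M. Tavakol, *The tautological ring of the moduli space $M_{2,n}^{rt}$*, Int. Math. Res. Not. (2014).
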